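\documentclass{amsart}
\usepackage{amssymb}
\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{ques}{Question}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cl}{\operatorname{Cl}}
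\newcommand{\eps}{\varepsilon}

\title[Prescribing the $2$-part and the $3$-part of $\Sha$]{Shafarevich-Tate Groups Over $\Q$ With Prescribed $2$-Part And $3$-Part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a finite abelian group of order $2^a3^b$. We show that infinitely many elliptic curves $y^2=x^3+k$ over $\Q$ have rank zero and Shafarevich-Tate group with $6$-primary part exactly $H\times H$. This proves a conjecture of P. L. Clark on elements of order $n$ in Shafarevich-Tate groups over $\Q$ for every $n=2^a3^b$. The $2$-part is controlled by quadratic twisting and the $3$-part by cubic twisting. Each operation destroys the work of the other, and we reconcile them by means of an averaged Chebotarev theorem.
\end{abstract}

\maketitle

\section*{Notation}
\noindent
We regard $\overline{\Q}$ as a subfield of $\mathbb{C}$ and denote complex conjugation by $c$ or by a bar. Roots of positive rational numbers are taken to be positive real. The absolute Galois group of a field $F$ is $G_F$.

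\medskip\noindent
Let $\zeta$ be a primitive cube root of unity and $K=\Q(\zeta)$. A rational prime is called \textbf{split} or \textbf{inert} according to its behavior in $K$. For a nonzero integer $k$, let $E_k$ be the elliptic curve $y^2=x^3+k$. Over $K$ it has complex multiplication by $\Z[\zeta]$.

\medskip\noindent
For $x\in\{0,1\}^n$, $S\subset\{1,\ldots,n\}$ and integers $\ell_1,\ldots,\ell_n$, we put $x_S=\prod_{i\in S}x_i$ and $\ell^x=\prod_i\ell_i^{x_i}$.

\medskip\noindent
If a $\Z[\zeta]$-module carries a conjugate-linear involution $*$, then because $\zeta+\bar\zeta=-1$,
\begin{equation}\label{AVG}
z^*=\pm z\quad\Longrightarrow\quad z=z'\pm z'^*,\ \text{ where } z'=-\zeta z.
\end{equation}

\section{Introduction}
\noindent
How large can the least degree of a closed point be on a genus one curve over $\Q$ which has points everywhere locally? By a theorem of Cassels \cite{CasselsIV}, this degree is the order of the class of the curve in the Shafarevich-Tate group of its Jacobian. Clark conjectured that every order occurs, and occurs arbitrarily often on a single elliptic curve \cite[Conjecture 2]{Clark}. Over $\Q$ the assertion is:

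\medskip
$(\mathrm{C}_n)$ \emph{The number of elements of order $n$ in $\Sha(\Q,E)$ is unbounded as $E$ ranges over the elliptic curves over $\Q$.}

\medskip\noindent
The primes for which $(\mathrm{C}_n)$ is known are $2,3,5,7$ and $13$ \cite{CasselsVI,Bolling,Fisher,Matsuno}. The proofs use rational isogenies, as do the density theorems of \cite{BKLS}, and isogenies over $\Q$ reach only finitely many $n$. Smith's work on quadratic twists \cite{Smith} goes much further at the prime $2$: it shows that $\Sha(\Q,E)[2^\infty]$ can be $H\times H$ for any finite abelian $2$-group $H$. At the prime $3$, Koymans and Smith \cite{KS} found the distribution of $3$-Selmer groups of cubic twists, Wu and Zhu \cite{WZ} prescribed elementary abelian $3$-parts in rank two, and the preprint \cite{Cyc} realizes $H\times H$ for every finite abelian $3$-group $H$ by twists over the CM field. These last results concern one prime at a time. Over global function fields of odd characteristic, Biswas and Creutz \cite{BC} recently proved Clark's conjecture for all $n$ prime to the characteristic.

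\medskip\noindent
Our purpose is to prescribe two primary components at once, over $\Q$.

\begin{mainthm}
Let $H$ be a finite abelian group of order $2^a3^b$. There are infinitely many sixth-power-free integers $k>0$ such that
\[E_k(\Q)=0\quad\text{and}\quad\Sha(\Q,E_k)[6^\infty]\cong H\times H.\]
For every $\epsilon>0$ and all large $X$, there are at least $X^{1/3-\epsilon}$ such $k\leq X$.
\end{mainthm}
\noindent
By the Cassels-Tate pairing, no other finite group can be the $6$-primary part of the Shafarevich-Tate group of an elliptic curve.

\begin{cor}
a) $(\mathrm{C}_n)$ holds for every $n=2^a3^b>1$. In particular, for each such $n$ there is a genus one curve over $\Q$ of index $n$ violating the Hasse Principle.\\
b) Let $F$ be a number field and $G$ a finite abelian group of order $2^a3^b$. Then $G$ embeds in $\Sha(F,E)$ for infinitely many elliptic curves $E_{/\Q}$.
\end{cor}
\begin{proof}
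For a), take $H=(\Z/n\Z)^r$. For b), choose $H$ such that $G$ embeds in $[F:\Q]H$, and recall that the kernel of $\Sha(\Q,E)\to\Sha(F,E)$ is killed by $[F:\Q]$.
\end{proof}
\noindent
To our knowledge, elements of order $6^j$ for all $j$ had not been found on elliptic curves over any fixed number field. We do not prove $(\mathrm{C}_n)$ for any $n$ with a prime factor larger than $3$; see $\S6$.

\medskip\noindent
The proof has two halves. In $\S2$ and $\S3$ we fix $p\in\{2,3\}$ and study the $2^n$ twists of order $p$ of a curve by the products $\ell^x$ of $n$ fixed primes. Their Selmer groups are the kernels of the values $A(x)$ of a single matrix of functions. A preliminary twist, chosen by Chebotarev conditions, makes $A$ whatever we like modulo the prime above $p$. For a good choice of this reduction, the carries in $p$-adic addition force some $A(x)$ to take a prescribed value to high precision. The idea of comparing higher Selmer groups across a cube of twists is Smith's \cite{Smith}, although we do not use his theorems. The change of local conditions at auxiliary primes follows Kolyvagin and Mazur-Rubin \cite{MRK,MR}.

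\medskip\noindent
The difficulty in treating both primes is that a quadratic twist changes $E[3]$ and a cubic twist changes $E[2]$. Thus the conditions on each preliminary twist depend on the other twist. In $\S4$ and $\S5$ we break this circle. A theorem of Lemke Oliver and Smith lets us take the quadratic twist so small that one choice serves for a rather dense set of cubic twists. We then twist by one more prime $w$, invisible to the $2$-Selmer group, and show that for most $w$ the conditions at $3$ can be met inside that dense set.

\section{Selmer groups on a cube of twists}

\subsection{The setting}
Fix $p\in\{2,3\}$. Put $\OO=\Z_p[\zeta]$, with uniformizer $\pi=2$ if $p=2$ and $\pi=\sqrt{-3}$ if $p=3$, and residue field $\F$. Thus $\pi^{p-1}\OO=p\OO$.

Let $E=E_k$ with $k>0$. The Tate module $T=T_pE$ is free of rank one over $\OO$, and $G_\Q$ acts semilinearly. Over $K$ we identify $T/\pi^e$ with $E[\pi^e]$. For a positive integer $h$ put
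\[E^h=E_{kh^{6/p}},\qquad\kappa_h(\sigma)=\sigma(h^{1/p})/h^{1/p}\in\mu_p.\]
The usual isomorphism $E^h\to E$ over $\Q(h^{1/p})$ identifies $T_pE^h$ with $T$, and we normalize the complex multiplication so that the Galois action is multiplied by $\kappa_h$.

Let $\theta:G_K\to\F^\times$ give the action on $T/\pi$. It is the Kummer character of $k^{p/6}$, and it is the same for $E$ and $E^h$. A split prime $v$ is \textbf{silent} (or $p$-silent) for $E$ if $k$ is not a $(6/p)$th power in $\Q_v$. Then $\theta$ is nontrivial at the places above $v$. Since $T/\pi$ is self-dual, all its local cohomology vanishes there.

We fix the following data:
\begin{itemize}
\item distinct primes $\ell_1,\ldots,\ell_n\equiv1\pmod{72}$ and an integer $N\geq n+2$;
\item a positive multiple $M$ of $72p^N\ell_1\cdots\ell_n$;
\item a field $F_0$, obtained from $\Q(\mu_M)$ by adjoining cube roots of some primes dividing $M$, which contains every $\ell_i^{1/p}$.
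\end{itemize}
Note that $F_0/\Q$ is Galois and $F_0/K$ is abelian. We call $E$ \textbf{suitable} if $\theta$ is nontrivial on $G_{F_0}$ and every split prime dividing $k\ell_1\cdots\ell_n$ is silent. All curves in $\S2$ and $\S3$ are suitable.

Let $R$ be the $\OO$-algebra of functions $\{0,1\}^n\to\OO$ generated by the $y_i=\pi x_i$. The products $y_S=\pi^{|S|}x_S$ form an $\OO$-basis, and
\[R_1:=R/\pi R=\F[y_1,\ldots,y_n]/(y_1^2,\ldots,y_n^2).\]
Conjugation of values is an involution of $R$ and of $R_1$. Regard $\TT=T\otimes_\OO R$ as a module of functions $t:\{0,1\}^n\to T$, and put
\[(\sigma t)(x)=\kappa_{\ell^x}(\sigma)\,\sigma(t(x))\qquad(\sigma\in G_\Q).\]
This preserves $\TT$, because $\kappa^{x_i}=1+\frac{\kappa-1}{\pi}y_i\in R$ for $\kappa\in\mu_p$. Evaluation at $x$ maps $\TT$ equivariantly onto the Tate module of $E^{\ell^x}$.

On the cohomology over $K$ of $T/\pi^e$ and $\TT/\pi^e$, the nontrivial element of $\Gal(K/\Q)$ induces a conjugate-linear involution $*$. On cocycles, $z^*(g)=\varphi z(\varphi^{-1}g\varphi)$ for any $\varphi\in G_\Q\setminus G_K$.

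\subsection{Special primes}
A prime $q$ is \textbf{special} if $q\equiv-1\pmod M$. Such a prime is inert. Since $c$ inverts the $3$-group $\Gal(F_0/\Q(\mu_M))$, the special primes are those whose Frobenius in $F_0$ is conjugate to $c$. For each special prime we choose a decomposition group, and in it a Frobenius element $\varphi_q$ which equals $c$ on $F_0$.

Suppose $q\nmid k$. Then $E$ is supersingular at $q$, so $\varphi_q^2=-q$ on $T$. Hence $G_{K_q}$ acts trivially on $T/p^N$ and on $\TT/p^N$. Choose a generator $u_q$ of $T/p^N$ with
\[\varphi_qu_q=\eps_qu_q,\qquad\eps_q=\pm1.\]
We call $\eps_q$ the \textbf{sign} of $q$. If $p=3$ it is $-\left(\frac kq\right)$. If $p=2$, Hilbert's Theorem 90 gives a fixed generator, and multiplying this by the unit $\sqrt{-3}\equiv1\pmod2$ reverses the sign. So in that case either sign is available.

The group $G_{K_q}^{\rm ab}/p^N$ is free over $\Z/p^N$ on $\varphi_q^2$ and a generator $\tau_q$ of inertia. For a class $z$ with values in $T/\pi^e$ or $\TT/\pi^e$, where $\pi^e\mid p^N$, define coordinates by
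\[z(\tau_q)=a_q(z)u_q,\qquad z(\varphi_q^2)=b_q(z)u_q.\]
Thus $z$ is unramified at $q$ if $a_q(z)=0$. We call it \textbf{transverse} at $q$ if it vanishes on $\varphi_q^2$. As $\varphi_q$ inverts $\tau_q$ and fixes each $\ell_i^{1/p}$,
\begin{equation}\label{CONJ}
a_q(z^*)=-\eps_q\overline{a_q(z)},\qquad b_q(z^*)=\eps_q\overline{b_q(z)}.
\end{equation}

The cup product on $H^1(K_q,\Z/p^N)$ is alternating, since $-1$ is a $p^N$th power in $K_q$. The Weil pairing on $T/p^N$ is a unit multiple of the perfect alternating form $(su_q,tu_q)\mapsto\Tr(s\bar t/\sqrt{-3})$. So we may scale $\tau_q$ to make the local Tate pairing on $H^1(K_q,T/p^N)$ equal to
\begin{equation}\label{PAIR}
\langle z,z'\rangle_q=\Tr\left(\frac{a_q(z)\overline{b_q(z')}-b_q(z)\overline{a_q(z')}}{\sqrt{-3}}\right)\in\Z/p^N.
\end{equation}
The same formula holds for every $E^{\ell^x}$.

\subsection{Local conditions}
Let $\Gamma=\Gal(K(\ell_1^{1/p},\ldots,\ell_n^{1/p})/K)$. We consider $G_K$-modules
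\[W=T/\pi^e\otimes_\OO\Lambda,\]
where $\pi^e\mid p^N$ and $\Lambda$ is an $\OO[\Gamma]$-module which is free of finite rank over $\OO$. Examples are $\TT/\pi^e$ and $E^{\ell^x}[\pi^e]$.

If $v>2$ is inert, every rational $v$-adic unit is a sixth power in $K_v$. Also the $\ell_i$ are sixth powers in $\Q_2$ and $\Q_3$. So at every nonsplit prime $v$, the group $G_{K_v}$ acts trivially on $\Lambda$. There we take as local condition the Kummer image of $E(K_v)$, tensored with $\Lambda$. At places above split primes we take the unramified classes; at the silent ones $H^1(K_v,W)=0$. For $W=E^{\ell^x}[\pi^e]$ these are the usual Selmer conditions.

Let $P$ be a finite set of special primes not dividing $k$. The \textbf{$P$-conditions} are obtained by substituting the transverse condition at each $q\in P$. They define a Selmer group $\Sel^P(W)\subset H^1(K,W)$, and we omit $P$ when it is empty. For $T/\pi^e$ and $\TT/\pi^e$ these conditions are stable under $*$.

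\begin{lemma}\label{TWIST}
Let $h\equiv1\pmod{72}$ be the product of the primes in $P$ and of some silent primes. Then $E^h$ is suitable and has the same module $\TT/\pi$ as $E$. On this module, the local conditions for $E^h$ are the $P$-conditions for $E$.
\end{lemma}
\begin{proof}
The first assertion holds because $\kappa_h\equiv1\pmod\pi$. The conditions at split primes agree by definition. At a nonsplit prime $v\notin P$, the number $h$ is a $p$th power in $K_v$, so our isomorphism $E^h\to E$ is defined over $K_v$.

At $q\in P$, inertia acts on $E^h[p^\infty]$ through all of $\mu_p$. So the $p$-primary part of $E^h(K_q)$ is $E^h[\pi]$, and the Kummer image consists of the maps $\sigma\mapsto(\kappa_h(\sigma)-1)t$ with $t\in E[\pi^2]$. As $\varphi_q$ inverts $\mu_p$, the cocycle relation gives $\kappa_h(\varphi_q^2)=1$. Hence the Kummer image is the transverse line.
\end{proof}

\begin{lemma}\label{FREE}
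Suppose $\Sel^P(T/\pi)=0$, and let $I$ be a finite set of special primes not dividing $k$. For every $W$ as above, the group of classes in $H^1(K,W)$ satisfying the $P$-conditions outside $I$ maps isomorphically onto
\[\bigoplus_{q\in I}H^1(K_q,W)/(\text{the $P$-condition at }q).\]
\end{lemma}
\begin{proof}
Filter $W$ by powers of $\pi$. Refine this filtration using a $\Gamma$-stable flag in $\Lambda/\pi$, which exists since $\Gamma$ is a $p$-group. All graded pieces are then $T/\pi$. In each of the exact sequences $0\to W'\to W''\to W'''\to0$ used here, the local conditions on $W''$ map into those on $W'''$ and pull back to those on $W'$. For the powers of $\pi$ and the Kummer condition, this is because a class is Kummer exactly when it dies in $H^1(K_v,E)$. For the flag at a nonsplit prime, the sequence splits locally. For the remaining conditions it is immediate. By induction, $\Sel^P(W)=0$.

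The Cartier dual of $W$ is $T/\pi^e\otimes\Lambda'$, with $\Lambda'$ the conjugate dual of $\Lambda$. The Kummer, unramified and transverse conditions are self-dual, so the dual Selmer group is $\Sel^P(T/\pi^e\otimes\Lambda')=0$. Now apply Poitou-Tate duality \cite[Thm. 2.3.4]{MRK}.
\end{proof}

\subsection{The linking matrix}
Keep the hypotheses of Lemma \ref{FREE}. For $q\in I$ put
\[(\alpha_q,\beta_q,\eta_q)=\begin{cases}(b_q,\ a_q,\ \eps_q)&q\in P,\\(a_q,\ -b_q,\ -\eps_q)&q\notin P.\end{cases}\]
The $P$-condition at $q$ is then $\alpha_q=0$. By Lemma \ref{FREE}, for each $j\in I$ there is a unique $z_j\in H^1(K,\TT/p^N)$ satisfying the $P$-conditions outside $I$, with $\alpha_j(z_j)=1$ and $\alpha_i(z_j)=0$ for $i\neq j$. This class does not change when $I$ is enlarged. The \textbf{linking matrix} of $(P,I)$ is
\[A=\big(\beta_i(z_j)\big)_{i,j\in I},\]
with entries in $R/p^N$. Lemma \ref{FREE} also shows that the images of the $z_j$ are the corresponding bases for $\TT/\pi$, for $T/\pi$ and for $E^{\ell^x}[p^N]$.

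Given signs $\eta_i$, call a square matrix $B$ over $R_1$ \textbf{admissible} if it has zero diagonal and $B_{ji}=\overline{B_{ij}}=-\eta_i\eta_jB_{ij}$.

\begin{lemma}\label{SYM}
We have $z_j^*=\eta_jz_j$ and $\overline{A_{ij}}=-\eta_i\eta_jA_{ij}$. For all $x$ we have $A_{ji}(x)=\overline{A_{ij}(x)}$ and $2A_{ii}(x)=0$. The reduction of $A$ modulo $\pi$ is admissible.
\end{lemma}
\begin{proof}
By (\ref{CONJ}), $\alpha_q(z^*)=\eta_q\overline{\alpha_q(z)}$ and $\beta_q(z^*)=-\eta_q\overline{\beta_q(z)}$. Together with the uniqueness of $z_j$, this gives the first two identities.

The numerator in (\ref{PAIR}) equals $\beta_q(z)\overline{\alpha_q(z')}-\alpha_q(z)\overline{\beta_q(z')}$. Apply global reciprocity on $E^{\ell^x}$ to $\lambda z_j(x)$ and $z_i(x)$, for $\lambda\in\OO$. Only primes in $I$ contribute, and we get
\[\Tr\big(\lambda(A_{ij}(x)-\overline{A_{ji}(x)})/\sqrt{-3}\big)=0.\]
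Hence $A_{ij}(x)=\overline{A_{ji}(x)}$. Since $\overline{A_{ii}}=-A_{ii}$, it follows that $2A_{ii}(x)=0$.

Finally, if all values of $\sum c_Sy_S\in R$ are divisible by $p^{N-1}$, then so is every $c_S\pi^{|S|}$. As $N-1>n$, every $c_S$ is then divisible by $\pi$. So the pointwise identities give admissibility.
\end{proof}

\subsection{Choosing special primes}
A \textbf{family} is a list of suitable curves $E_{k_1},\ldots,E_{k_s}$ whose characters $\theta_\nu$ have distinct kernels in $G_K$ but agree on $G_{F_0}$. They cut out a common extension $F_1/F_0$ of degree $6/p$. An \textbf{auxiliary field} is an extension $F'/F_0$ of $p$-power degree which is Galois over $\Q$ and abelian over $K$.

A \textbf{test} is a pair $(L,\CC)$, where $L\supset F_0$ is finite Galois over $\Q$ and $\CC\subset\Gal(L/\Q)$ is a conjugacy class lying over the class of $c$ in $\Gal(F_0/\Q)$. A prime \textbf{passes} the test if it is unramified in $L$ with Frobenius in $\CC$; it is then special. The test is \textbf{marked} by a prime $w\nmid M$ if the inertia groups above $w$ generate $\Gal(L/F_0)$.

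\begin{lemma}\label{CHEB}
Fix a family, an auxiliary field $F'$ and a sign $\eps$. For each $\nu$, let $W_\nu$ be the module $\TT/\pi$ of $E_{k_\nu}$, and let $z_{\nu j}\in H^1(K,W_\nu)$ be finitely many $R_1$-independent classes with $z_{\nu j}^*=\eta_{\nu j}z_{\nu j}$, $\eta_{\nu j}=\pm1$. Let $b_{\nu j}\in R_1$ satisfy $\overline{b_{\nu j}}=\eps\eta_{\nu j}b_{\nu j}$. Put $F=F'F_1$, and let $L/F$ be the extension cut out by the $z_{\nu j}$.\\
a) There is a test $(L,\CC)$ such that for every $q\nmid k_1\cdots k_s$ passing it, and for appropriate choices of $\varphi_q$ and the $u_q$, the element $\varphi_q$ equals $c$ on $F'$, the sign of $q$ is $\eps$ for each curve, and $b_q(z_{\nu j})=b_{\nu j}$.\\
b) If $F/F_0$ is totally ramified above $w\nmid M$, then the test is marked by $w$.\\
The same statements hold with $T/\pi$ and $\F$ in place of $\TT/\pi$ and $R_1$.
\end{lemma}
\begin{proof}
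The group $G_F$ acts trivially on each $W_\nu$, and $L/\Q$ is Galois since $z^*_{\nu j}=\pm z_{\nu j}$. We claim that the $G_K$-equivariant map
\[G_F\to\prod_{\nu,j}W_\nu,\qquad g\mapsto(z_{\nu j}(g))\]
is surjective.

The image of $G_K$ in $\prod_\nu R_1^\times$ is the product of its prime-to-$p$ part and its $p$-part. The former generates the ring $\prod_\nu\F$, since the $\theta_\nu$ are surjective with distinct kernels. The latter contains, for each $i$, a diagonal element $1+\lambda y_i$ with $\lambda\in\F^\times$. So $G_K$ generates the ring $\prod_\nu R_1$, and the image of our map is a product over $\nu$ of $R_1$-submodules. A proper submodule of a free $R_1$-module is killed by a nonzero linear form with values in $\F\, y_1\cdots y_n$. So if the claim fails, then for some $\nu$ a nontrivial $R_1$-combination of the $z_{\nu j}$ vanishes on $G_F$. But $H^1(F/K,W_\nu)=0$, because $\Gal(F/K)$ is abelian and has an element $\sigma$ with $\sigma-1$ invertible on $W_\nu$. This contradicts independence and proves the claim.

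a) Choose $\varphi_0\in G_\Q$ which equals $c$ on $F'$, and generators $u_\nu$ of the modules $T/\pi$ with $\varphi_0u_\nu=\eps u_\nu$. For $p=2$ we can take $\varphi_0=c$. For $p=3$ we have $F_1\not\subset F'$, so $\varphi_0$ can be made to act on $\sqrt{k_1}$ with either sign. It acts on every $\sqrt{k_\nu}$ with the same sign, as $\sqrt{k_\nu/k_1}$ is a real element of $F_0$. In both cases $\varphi_0^2$ acts trivially on $W_\nu$.

If $z^*=\eta z$ and $g\in G_K$ acts trivially on $W_\nu$, then $z(\varphi_0g\varphi_0^{-1})=\eta\varphi_0z(g)$. Thus $z(\varphi_0^2)$ lies in the $\eta$-eigenspace of $\varphi_0$, and for $g\in G_F$,
\[z\big((g\varphi_0)^2\big)=(1+\eta\varphi_0)z(g)+z(\varphi_0^2).\]
By (\ref{AVG}), $1+\eta\varphi_0$ maps onto this eigenspace, which is $\{bu_\nu:\bar b=\eps\eta b\}$. By the claim, some $g$ gives all the required values. Let $\CC$ be the class of $g\varphi_0$, and choose $\varphi_q$ to equal $g\varphi_0$ on $L$.

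b) An inertia group above $w$ surjects onto $\Gal(F/F_0)$. It contains an element $\sigma$ acting on every $W_\nu$ by a scalar of $\F$ different from $1$. The commutators of $\sigma$ with $\Gal(L/F)$ then fill out $\Gal(L/F)$.

The proof for $T/\pi$ is the same, with the $y_i$ omitted.
\end{proof}

\noindent
From now on put $\eps_i=(-1)^i$ for $1\leq i\leq2r$. A \textbf{pattern} is a $2r\times2r$ matrix over $R_1$ which is admissible for these signs. A set $P$ of special primes not dividing $k$ \textbf{prepares} $E$ with pattern $B$ if $P=P_0\sqcup\{q_1,\ldots,q_{2r}\}$, where
\begin{itemize}
\item $\Sel^{P_0}(T/\pi)=0$;
\item $q_i$ has sign $-\eps_i$;
\item the linking matrix of $(P_0,\{q_1,\ldots,q_{2r}\})$ reduces to $B$ modulo $\pi$.
\end{itemize}
We call $\Sel^P(T/\pi)$ \textbf{balanced} if $p=2$ and its $\F$-dimension is even, or if $p=3$ and its two eigenspaces for $*$ have equal dimension.

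\begin{prop}\label{PREP}
Fix a family, an auxiliary field $F'$ and patterns $B_1,\ldots,B_s$. Suppose that for each curve $\Sel(T/\pi)$ is balanced of dimension at most $2r_0$. There is a procedure with $2r_0+2r$ rounds, of the following kind. In each round the earlier choices determine a test $(L,\CC)$, and we choose any new prime $q\nmid k_1\cdots k_s$ passing it. Whatever our choices, the resulting set of primes prepares $E_{k_\nu}$ with pattern $B_\nu$ for every $\nu$. Moreover:\\
(i) $[L:\Q]$ is bounded in terms of $[F':\Q]$, $n$, $r$ and $s$.\\
(ii) A prime ramified in $L$ divides $Mk_1\cdots k_s$, ramifies in $F'$, or was chosen earlier.\\
(iii) Each chosen prime has Frobenius conjugate to $c$ in $F'$.\\
(iv) If $F'F_1/F_0$ is totally ramified above $w\nmid M$, then every test is marked by $w$.
\end{prop}
\begin{proof}
All the tests come from Lemma \ref{CHEB}, with at most $2r+1$ classes for each curve. This gives (i) through (iv).

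Let $P$ be the set chosen so far, and suppose that $z\in\Sel^P(T/\pi)$ has $b_q(z)=1$. If $z'\in\Sel^{P\cup\{q\}}(T/\pi)$, then by reciprocity $z$ and $z'$ are orthogonal at $q$. The unramified and transverse lines pair nontrivially, so $z'$ is locally trivial at $q$. Hence
\begin{equation}\label{DROP}
\Sel^{P\cup\{q\}}(T/\pi)=\ker\big(b_q:\Sel^P(T/\pi)\to\F\big).
\end{equation}
If $p=3$, then by (\ref{CONJ}) it is the $\eps_q$-eigenspace which loses a dimension.

The first $2r_0$ rounds come in pairs. We choose $q_+$ of sign $+1$ and then $q_-$ of sign $-1$, treating all the curves at once. If the Selmer group of a curve is balanced and nonzero, it has a nonzero class with $z^*=z$ (by Hilbert's Theorem 90 if $p=2$), and we require $b_{q_+}(z)=1$. If it is zero, we require nothing. In that case Lemma \ref{SYM} shows that the new Selmer group is the line spanned by the image of $z_{q_+}$, and $z_{q_+}^*=-z_{q_+}$. In either case the new Selmer group has a nonzero class with $z^*=-z$, and we require $b_{q_-}(z)=1$. By (\ref{DROP}), each pair of rounds preserves balance, lowers a positive dimension by two, and leaves dimension zero unchanged. We arrive at a set $P_0$ with $\Sel^{P_0}(T/\pi)=0$ for every curve.

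Now choose $q_1,\ldots,q_{2r}$ in turn, with $q_i$ of sign $-\eps_i$, so that $\eta_{q_i}=\eps_i$. For the $\nu$th curve and $j<i$, require
\[b_{q_i}(z_{q_j})\equiv-(B_\nu)_{ij}\pmod\pi.\]
The classes $z_{q_j}$ modulo $\pi$ are independent, and admissibility of $B_\nu$ is exactly the symmetry needed in Lemma \ref{CHEB}. This fixes the reduced linking matrix below the diagonal, and Lemma \ref{SYM} determines the rest.
\end{proof}

\section{Prescribing one primary component}

\subsection{A lemma on carries}
The next argument is in the tradition of Chevalley-Warning and Olson \cite{Olson}. For this use of binomial coefficients see also \cite{Wilson}.

\begin{lemma}\label{CARRY}
Let $j\geq1$ and $J=p^j-1$. Let $\BB_1,\ldots,\BB_m$ be collections of subsets of $\{1,\ldots,n\}$, where $\BB_i$ consists of $J$ sets of size $\delta_i\geq 1$, and suppose that these $mJ$ sets partition $\{1,\ldots,n\}$. Let
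\[g_i(x)=\sum_{S\in\BB_i}x_S+\sum_Sc_{i,S}x_S,\qquad c_{i,S}\in\Z_p,\]
where $|S|<\delta_ip^{v_p(c_{i,S})}$ whenever $c_{i,S}\neq0$. Then $(g_1,\ldots,g_m)$ maps $\{0,1\}^n$ onto $(\Z/p^j)^m$.
\end{lemma}
\begin{proof}
The hypothesis does not restrict the constant terms, so it suffices to find a common zero modulo $p^j$. By Lucas' theorem, $\binom{g-1}{J}$ is nonzero modulo $p$ exactly when $p^j\mid g$. For $x\in\{0,1\}^n$ we have, in $\F_p[[X]]$,
\[(1+X)^{g_i(x)-1}=(1+X)^{-1}\prod_{S\in\BB_i}(1+x_SX)\prod_S\Big(1+x_S\big((1+X)^{c_{i,S}}-1\big)\Big).\]
A term $x_SX^e$ with $e>0$ in a factor of the last product has $e\geq p^{v_p(c_{i,S})}$, so $|S|<\delta_ie$. Therefore the coefficient of $X^J$ is $\prod_{S\in\BB_i}x_S$ plus terms of degree less than $\delta_iJ$. Multiplying over $i$,
\[\prod_i\binom{g_i(x)-1}{J}\equiv x_1\cdots x_n+(\text{terms of degree less than }n)\pmod p.\]
The alternating sum of the right side over $\{0,1\}^n$ is $\pm1$. So the left side is nonzero for some $x$.
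\end{proof}

\subsection{From a pattern to a Selmer group}

\begin{lemma}\label{MATRIX}
Suppose that $P$ prepares $E$ with pattern $B$, and let $h$ be as in Lemma \ref{TWIST}. There is a $2r\times2r$ matrix $A$ over $R/p^N$ which reduces to $B$, satisfies the identities of Lemma \ref{SYM} for the signs $\eps_i$, and has
\[\Sel_{p^N}(E^{h\ell^x}/K)\cong\ker A(x)\subset(\OO/p^N)^{2r}\]
for all $x$. Here $*$ acts by $(b_i)\mapsto(\eps_i\overline{b_i})$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{CHEB} repeatedly to the single curve $E$, with $F'=F_0(h^{1/p})$, and use the Chebotarev density theorem. We obtain a set $Q=\{q_1',\ldots,q_{2r}'\}$ of special primes not dividing $hk$, with $q_i'$ of sign $\eps_i$, such that the linking matrix of $(P_0,\{q_1,\ldots,q_{2r}\}\cup Q)$ reduces to the admissible matrix
\[\begin{pmatrix}B&1\\1&0\end{pmatrix}.\]
The decomposition groups at $Q$ fix $h^{1/p}$, so we may use the same coordinates there for $E$ and $E^h$.

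By Lemma \ref{TWIST}, the classes in $H^1(K,\TT/\pi)$ which satisfy the local conditions for $E^h$ outside $Q$ are those combinations $\sum\lambda_iz_{q_i}+\sum\lambda_i'z_{q_i'}$ which are transverse at the $q_i$. This means $B\lambda+\lambda'=0$. Their coordinate vectors at $Q$ are $b=-\lambda$ and $a=\lambda'=Bb$. In particular $\Sel^Q(\TT/\pi)=0$ for $E^h$. Multiplication by $y_1\cdots y_n$ embeds $T/\pi$ in $\TT/\pi$. It respects the local conditions, and it is injective on $H^1$ because $\theta\neq1$. So $\Sel^Q(T/\pi)=0$ for $E^h$ as well.

Let $A$ be the linking matrix of $(Q,Q)$ for $E^h$. We have just seen that it reduces to $B$. By Lemma \ref{FREE}, the classes in $H^1(K,E^{h\ell^x}[p^N])$ satisfying the Selmer conditions outside $Q$ are parameterized by their vectors $b$, and they have $a=A(x)b$. The Selmer group is defined by $a=0$, and (\ref{CONJ}) gives the action of $*$.
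\end{proof}

\begin{thm}\label{CUBE}
Let $H_p$ be a finite abelian $p$-group of rank $r$, and let $s\geq1$. There exist $n$, $N_0$ and patterns $B_1,\ldots,B_s$, depending only on $H_p$ and $s$, with the following property whenever $N\geq N_0$. Suppose that $P$ prepares $E_{k_\nu}$ with pattern $B_\nu$ for $1\leq\nu\leq s$, and that $h$ is as in Lemma \ref{TWIST} for each of these curves. Then there is $x\in\{0,1\}^n$ such that
\[\Sel_{p^\infty}(E_{k_\nu}^{h\ell^x}/\Q)\cong H_p\times H_p\qquad\text{for all }\nu.\]
\end{thm}
\begin{proof}
Write $H_p=\bigoplus_{i=1}^r\Z/p^{j_i}$ with $1\leq j_i<j$. To each triple $(\nu,i,i')$ with $1\leq i<i'\leq2r$ attach the sign $\eta=-\eps_i\eps_{i'}$ and numbers $\delta,\gamma$ as follows:
\[\begin{array}{c|cccc}
(p,\eta)&(2,+)&(2,-)&(3,+)&(3,-)\\\hline
\delta&1&1&2&1\\
\gamma&2&2\sqrt{-3}&-3&\sqrt{-3}
\end{array}\]
In every case $\gamma\equiv\pi^\delta\pmod{\pi^{\delta+1}}$, and $\gamma\Z_p=\{\lambda\in\pi\OO:\bar\lambda=\eta\lambda\}$. Give each triple its own collection $\BB$ of $p^j-1$ disjoint sets of size $\delta$, and choose $n$ so that all these sets partition $\{1,\ldots,n\}$. Put $N_0=n+j+2$ and
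\[(B_\nu)_{ii'}=\sum_{S\in\BB}y_S.\]
These entries extend uniquely to patterns $B_\nu$.

Let $A_\nu$ be the matrices of Lemma \ref{MATRIX}. By (\ref{AVG}), the entry $(A_\nu)_{ii'}$ lifts to some $f\in R$ with $\bar f=\eta f$. Then $f-\gamma\sum_{S\in\BB}x_S$ lies in $\pi R$ and has the same symmetry. Hence
\[f/\gamma=\sum_{S\in\BB}x_S+\sum_Sc_Sx_S,\qquad c_S\in\Z_p\cap\pi^{|S|+1-\delta}\OO.\]
If $c_S\neq0$ and $v=v_p(c_S)$, then
\[|S|\leq(p-1)v+\delta-1<\delta p^v.\]
So Lemma \ref{CARRY} applies to all the functions $f/\gamma$ together. It gives an $x$ such that, for every $\nu$ and modulo $p^j$, the entry of $A_\nu(x)$ in position $(2i-1,2i)$ is $p^{j_i}$ and all other entries above the diagonal vanish. By the identities of Lemma \ref{SYM},
\[A_\nu(x)\equiv\bigoplus_{i=1}^r\begin{pmatrix}0&p^{j_i}\\p^{j_i}&0\end{pmatrix}\pmod{p^j}.\]

Put $E'=E_{k_\nu}^{h\ell^x}$. Since $E'(K)[p]=0$, we get
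\[\Sel_{p^\infty}(E'/K)[p^j]\cong\bigoplus_i(\OO/p^{j_i})^2.\]
This group is killed by $p^{j-1}$, so it is the whole of $\Sel_{p^\infty}(E'/K)$. The involution $*$ acts on each coordinate by conjugation up to sign, so its fixed subgroup is $H_p\times H_p$.

This fixed subgroup is the Selmer group over $\Q$. Indeed, inflation-restriction identifies $H^1(\Q,E'[p^\infty])$ with the fixed classes. At a nonsplit place $v$, including the infinite one, (\ref{AVG}) gives $H^1(K_v/\Q_v,E'(K_v))=0$. So the local conditions over $\Q$ and over $K$ correspond.
\end{proof}

\section{Three results on average}
\noindent
To use Proposition \ref{PREP} we must bound the Selmer groups from which it starts, and find primes which pass its tests.

\subsection{The initial Selmer groups}

\begin{thm}[Alp\"oge-Bhargava-Shnidman {\cite[Thm. 1.4]{ABS}}]\label{ABSTHM}
For fixed $k_0\neq0$, the average size of $\Sel_2(E_{k_0m^2}/\Q)$ over the integers $m$ is $3$. In particular $\sum_{1\leq m\leq X}\#\Sel_2(E_{k_0m^2}/\Q)\ll X$.
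\end{thm}

\begin{lemma}\label{SIEVE}
Uniformly for positive squarefree $\Delta\equiv1\pmod4$ with $3\nmid\Delta$ and $\Delta\leq Y^{1/100}$,
\[\sum_{\substack{Y<w\leq2Y\\w\equiv1\ (4)\ \text{prime}}}\#\Cl(\Q(\sqrt{\Delta w}))[3]\ll\frac Y{\log Y}.\]
\end{lemma}
\begin{proof}
By class field theory, the summand is one more than twice the number of cubic fields of discriminant $\Delta w$. Such a field is partially ramified at the primes dividing $\Delta$, and at no other prime below $Y$.

Let $g$ be multiplicative with $g(v)=v/(v^2+v+1)$ for primes $v$. By Taniguchi and Thorne \cite[Thm. 1.3]{TT}, for squarefree $f$ prime to $6$, the number of totally real cubic fields of discriminant at most $X$ which are partially ramified at every prime dividing $f$ is
\[\frac{g(f)X}{12\zeta(3)}+O(X^{5/6}f^2),\]
where $\zeta(3)$ is the value of the Riemann zeta function. Take $X=2\Delta Y$ and the fields partially ramified at all $v\mid\Delta$. Use Selberg's upper bound sieve to remove those partially ramified at some $v\nmid6\Delta$ with $v<Y^{1/200}$. The number remaining is
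\[\ll Y\prod_{v\mid\Delta}vg(v)\prod_{v<Y^{1/200},\ v\nmid6\Delta}(1-g(v))+Y^{9/10}.\]
Since $vg(v)\leq1-g(v)$, this is $O(Y/\log Y)$.
\end{proof}

\subsection{Passing tests}
For a character $\chi$ of $\Gal(L/\Q)$, let $\chi(q)$ be its value on Frobenius, or $0$ if $q$ ramifies. Let $\Delta_L$ be the absolute value of the discriminant of $L$.

\begin{thm}[Lemke Oliver-Smith {\cite[Def. 1.8, Thm. 1.9]{LOS}}]\label{LOSTHM}
Fix $D\geq2$ and $0<\epsilon<1$. There is $c_0>0$ with the following property. As $X\to\infty$, all but $X^{\epsilon+o(1)}$ of the nontrivial Galois extensions $L/\Q$ with $[L:\Q]\leq D$ and $\Delta_L\leq X$ satisfy
\[\Big|\sum_{q\leq U}\chi(q)\Big|\leq\frac U{\log U}\exp(-c_0\sqrt{\log U})\]
for every faithful irreducible $\chi$ and every $U\geq(\log\Delta_L)^{2+D/(2\epsilon)}$.
\end{thm}
\noindent
Fix $M$, $F_0$ and constants $C,D$, and let $Z$ be large. Implied constants may depend on the fixed data. Call a test \textbf{small} if $[L:\Q]\leq D$ and the product of the primes ramified in $L$ is at most $Z^C$. Let $\SSS$ be the set of special primes in $(Z,2Z]$, and put
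\[\omega=\exp(-(\log\log Z)^3).\]

\begin{prop}\label{PASS}
There are a constant $C'$ and a set $\EE$ of at most $Z^{1/2}$ primes with the following properties.\\
a) Put $U=(\log Z)^{C'}$. A small test marked by a prime outside $\EE$ is passed by $\gg U/\log U$ primes $q\leq U$.\\
b) Let $\PP\subset\SSS$ satisfy $\#\PP\geq\omega\#\SSS$. For all but $O(1/\omega)$ primes $w>2Z$ outside $\EE$, every small test which is marked by $w$ and unramified at all other primes larger than $2Z$ is passed by some prime in $\PP$.
\end{prop}
\begin{proof}
Consider the Galois fields of degree at most $D^2$ whose ramified primes have product at most $Z^{2C}$. Their discriminants are $Z^{O(1)}$. Apply Theorem \ref{LOSTHM} with $\epsilon$ small, and let $\EE$ be the set of primes ramified in an exceptional field. Then $\#\EE\leq Z^{1/2}$. If an irreducible character $\chi$ of one of our fields is ramified at a prime outside $\EE$, then the field cut out by $\chi$ is not exceptional. So for a suitable $C'\geq2$,
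\begin{equation}\label{CANCEL}
\sum_{q\leq U'}\chi(q)\ll U'\exp(-c_0\sqrt{\log U'})\qquad(U'\geq U).
\end{equation}
Here and below, the $O(\log Z)$ ramified primes are negligible.

Let $(L,\CC)$ be a small test marked by $w$. Expand the indicator function of $\CC$ as
\begin{equation}\label{EXPAND}
1_\CC=f_0+\sum_\chi a_\chi\chi,\qquad a_\chi\ll1,
\end{equation}
where $\chi$ runs over the irreducible characters nontrivial on $\Gal(L/F_0)$. All of these are ramified at $w$. The function $f_0$ is the average of $1_\CC$ over cosets of $\Gal(L/F_0)$. It is nonnegative, and at least $1/D$ on the Frobenius of any special prime. Now a) follows from (\ref{CANCEL}) and the prime number theorem modulo $M$.

For b), suppose that $n_0$ primes $w$ fail. For each, choose a test which witnesses this and sum (\ref{EXPAND}) over $\PP$. We get an irreducible $\chi_w$, ramified at $w$ and at no other prime larger than $2Z$, with $|\sum_{q\in\PP}\chi_w(q)|\gg\#\PP$. By Cauchy-Schwarz,
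\[n_0^2\,\#\PP\ll\sum_{w,w'}\Big|\sum_{Z<q\leq2Z}\chi_w(q)\overline{\chi_{w'}(q)}\Big|.\]
Let $w\neq w'$, and let $\psi$ be an irreducible constituent of $\chi_w\overline{\chi_{w'}}$. Then $\chi_w$ is a constituent of $\psi\chi_{w'}$. As $\chi_{w'}$ is unramified at $w$, the character $\psi$ must be ramified there. Thus (\ref{CANCEL}) applies to $\psi$, and
\[n_0^2\,\omega\frac Z{\log Z}\ll n_0\frac Z{\log Z}+n_0^2Z\exp(-c_0\sqrt{\log Z}).\]
The last term is negligible compared with the left side, so $n_0\ll1/\omega$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Balanced curves}\label{BAL}
Suppose that $k$ is not a square in $K$. Let $\phi:E_k\to E_{-27k}$ be the rational $3$-isogeny. For $p=3$, the two eigenspaces of $\Sel(T/\pi)$ are $\Sel_\phi(E_k/\Q)$ and $\Sel_{\hat\phi}(E_{-27k}/\Q)$. Let $\rho(k)$ be the dimension of the first minus that of the second. Cassels' formula \cite{CasselsVIII} reads
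\[\rho(k)=\sum_v\rho_v(k),\qquad3^{\rho_v(k)}=\frac{\#\operatorname{coker}(\phi\mid E_k(\Q_v))}{\#\ker(\phi\mid E_k(\Q_v))}.\]
The term $\rho_v(k)$ depends only on the class of $k$ modulo sixth powers in $\Q_v$. For a prime $v>3$ it vanishes if $v\nmid k$, or if neither $k$ nor $-3k$ is a square in $\Q_v$. If $v>3$ is inert and $v^2\,\|\,k$, then $\rho_v(k)$ is $-1$ when $k$ is a square in $\Q_v$ and $+1$ otherwise. Indeed $3^{\rho_v}$ is the ratio of the Tamagawa numbers, and both curves have type IV.

The corank of $\Sel_{3^\infty}(E_k/\Q)$ is congruent to $\rho(k)$ modulo $2$ \cite[$\S4$]{DD}. By the $p$-parity theorem \cite[Thm. 1.4]{DD}, the coranks at $2$ and at $3$ have the same parity. So if $\rho(k)$ is even and $k$ is not a cube, then $\Sel_2(E_k/\Q)$ has even dimension. As in the proof of Theorem \ref{CUBE}, this group is the fixed part of $\Sel_2(E_k/K)$. Hence $\Sel(T/\pi)$ for $p=2$ is balanced, of $\F_4$-dimension $\dim_{\F_2}\Sel_2(E_k/\Q)$.

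Let $k_1$ be a product of $|\rho(5)|$ distinct primes $v\equiv-1\pmod9$ with $\left(\frac5v\right)$ equal to the sign of $\rho(5)$, and put $k_0=5k_1^2$. Each such $v$ is a cube in $\mathbb{R}$, in $\Q_3$, and in $\Q_{v'}$ for every inert $v'\neq v$. Therefore
\[\rho(k_0)=0.\]

\subsection{The fixed data}
Write $H=H_2\times H_3$, with ranks $r_2$ and $r_3$. Theorem \ref{CUBE} with $p=3$ and $s=1$ gives an integer $n_3$ and a pattern $B$. Theorem \ref{CUBE} with $p=2$ and $s=2^{n_3}$ gives an integer $n_2$ and patterns $B_x$ indexed by $x\in\{0,1\}^{n_3}$. Take $N$ large enough for both.

Choose distinct primes $\ell_1,\ldots,\ell_{n_3}\equiv1\pmod{72}$ with $\left(\frac5{\ell_i}\right)=-1$. Let $\WW$ be the set of primes $w\equiv1\pmod{72k_0\ell_1\cdots\ell_{n_3}}$ modulo which every $\ell_i$ is a cube but $k_0$ is not. Since $5\,\|\,k_0$, Kummer theory and the Chebotarev theorem show that $\WW$ has positive density. Choose distinct $l_1,\ldots,l_{n_2}\in\WW$. We use the $\ell_i$ for the cube of twists when $p=3$, and the $l_i$ when $p=2$. For both primes we take
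\[M=72\cdot6^Nk_0\prod\ell_i\prod l_i,\qquad F_0=\Q(\mu_M,\ell_1^{1/3},\ldots,\ell_{n_3}^{1/3}).\]

Our curve will be $E_k$ with
\begin{equation}\label{FINAL}
k=k_0\,(m\ell^x)^2\,(dw\,l^{x'})^3,\qquad x\in\{0,1\}^{n_3},\ x'\in\{0,1\}^{n_2}.
\end{equation}
Here $m>1$ and $d$ are each a product of an even number of distinct special primes, so $m\equiv d\equiv1\pmod M$, and $w\in\WW$ does not divide $M$. We approach this curve from two sides.

\medskip\noindent
\textbf{The $2$-family of $m$} consists of the curves with parameter $k_0(m\ell^x)^2$. The split primes dividing a parameter are among the $\ell_i$ and occur to the second power, and no parameter is a cube modulo any $l_i$. So all these primes are $2$-silent. The parameters are distinct modulo cubes and all have $5$-adic valuation $1$, so the characters $\theta$ have distinct kernels. They agree on $G_{F_0}$, and $F_1/F_0$ is totally ramified above each prime dividing $m$. Thus we have a family for $p=2$.

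The local terms $\rho_v$ are those of $k_0$, except for a term $\pm1$ at each prime dividing $m$. So $\rho$ is even, and the Selmer groups are balanced by $\S\ref{BAL}$.

\medskip\noindent
\textbf{The $3$-family of $dw$} consists of the curves with parameter $k_0(dw\,l^{x'})^3$. The split primes dividing a parameter occur to the third power, and no parameter is a square modulo any $\ell_i$. So all these primes are $3$-silent. The characters $\theta$ are distinct, agree on $G_{F_0}$, and ramify at $w$. Thus we have a family for $p=3$.

The number $dw\,l^{x'}$ is a square in $\mathbb{R}$ and in $\Q_v$ for $v\mid6k_1$. Every other bad prime divides the parameter to an odd power. Hence $\rho=\rho(k_0)=0$, and the Selmer groups are balanced.

\medskip\noindent
For a curve in the $3$-family, a class in $\Sel_\phi$ is locally trivial at the bad primes not dividing $6k_1$. It therefore restricts to a cubic character over $\Q(\sqrt{5dw\,l^{x'}})$ which is unramified outside $6k_1$, and this restriction is injective. So
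\[\#\Sel_\phi\ll\#\Cl\big(\Q(\sqrt{5dw\,l^{x'}})\big)[3],\]
with a constant depending only on $k_0$. By Lemma \ref{SIEVE} and Markov's inequality, there is an integer $r_0\geq1$, depending only on the data fixed so far, such that:

\medskip
$(\dagger)$ \emph{If $Y$ is large and $d\leq Y^{1/200}$, then for at least half of the $w\in\WW\cap(Y,2Y]$, every curve in the $3$-family of $dw$ has $\dim\Sel(T/\pi)\leq2r_0$.}

\medskip\noindent
Put $t=2r_0+2r_3$, fix an integer $\lambda\geq t+2$, and let $Y=Z^\lambda$ with $Z$ large. In Proposition \ref{PASS} take $C=\lambda+t+2$. Take $D$ to be the larger of the bounds in Proposition \ref{PREP}(i) for our two families, with $[F':F_0]\leq3$.

\subsection{One quadratic twist for many cubic twists}
To $(q_1,\ldots,q_t)\in\SSS^t$ attach $m=q_1\cdots q_t\leq(2Z)^t$. There are $\gg(Z/\log Z)^t$ tuples, and each $m$ comes from at most $t!$ of them. By Theorem \ref{ABSTHM} and Markov's inequality, at least half of the tuples have the following three properties: the $q_i$ are distinct, $q_1\notin\EE$, and every curve in the $2$-family of $m$ has $\#\Sel_2\ll(\log Z)^t$.

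For such a tuple, apply Proposition \ref{PREP} to the $2$-family, with the patterns $B_x$ and $F'=F_0$. There are $O(\log\log Z)$ rounds. As long as we choose primes at most $U$, the tests are small and are marked by $q_1$. So Proposition \ref{PASS}a) lets us continue to choose new primes at most $U$. The product $d$ of the chosen primes satisfies
\[d\leq\exp\big(O((\log\log Z)^2)\big).\]
Theorem \ref{CUBE}, with $h=dw$, now gives:

\medskip
$(\ddagger)$ \emph{If $w\in\WW$ is $2$-silent for every curve in the $2$-family of $m$, then there is an $x'$ such that, for all $x$, the curve given by (\ref{FINAL}) has $\Sel_{2^\infty}(E_k/\Q)\cong H_2\times H_2$.}

\medskip\noindent
There are few possible values of $d$. By the pigeonhole principle, for large $Z$ we may fix one value $d$ and a set
\[\MM\subset\SSS^t,\qquad\#\MM\geq2^t\omega\,\#\SSS^t,\]
of tuples with distinct entries, all of which satisfy $(\ddagger)$ with this $d$.

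\subsection{The cubic twist}
For $0\leq i\leq t$, call $(q_1,\ldots,q_i)\in\SSS^i$ \textbf{live} if a proportion at least $2^{t-i}\omega$ of its extensions to $\SSS^t$ lie in $\MM$. The empty tuple is live, and a live tuple of length $t$ belongs to $\MM$. Given a live tuple of length $i<t$, let $\PP$ be the set of $q\in\SSS$ which extend it to a live tuple. Then
\[2^{t-i}\omega\leq\frac{\#\PP}{\#\SSS}+2^{t-i-1}\omega,\]
so $\#\PP\geq\omega\#\SSS$.

These sets $\PP$ do not depend on $w$, and there are $O(Z^t)$ of them. Apply Proposition \ref{PASS}b) to each. Together with $\EE$, this excludes at most $Z^{t+1}$ primes $w$. By $(\dagger)$ there remain $\gg Y/\log Y$ primes $w\in\WW\cap(Y,2Y]$ for which the Selmer groups in the $3$-family of $dw$ have dimension at most $2r_0$. Fix one.

Let $F'$ be the compositum of $F_0$ and the cubic subfield of $\Q(\mu_w)$. Then $F'F_1/F_0$ has degree $6$ and is totally ramified above $w$. Apply Proposition \ref{PREP} to the $3$-family of $dw$, with this $F'$ and with the same pattern $B$ for every curve. There are exactly $t$ rounds. As long as we choose primes from $\SSS$, each test is small, is marked by $w$, and is unramified at all other primes larger than $2Z$. So if the tuple chosen so far is live, some prime in its set $\PP$ passes the next test. Choosing such a prime every time, we end with $(q_1,\ldots,q_t)\in\MM$ which prepares every curve in the $3$-family with pattern $B$. Put $m=q_1\cdots q_t$.

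The cubic subfield of $\Q(\mu_w)$ is real. So by Proposition \ref{PREP}(iii), each $q_i$ is a cube modulo $w$. The $\ell_i$ are also cubes modulo $w$, and $k_0$ is not. Hence $w$ is $2$-silent for the $2$-family of $m$, and $(\ddagger)$ provides an $x'$.

Now apply Theorem \ref{CUBE} with $p=3$ and $h=m$ to the single curve with parameter $k_0(dw\,l^{x'})^3$. It provides an $x$ for which the curve given by (\ref{FINAL}) has $\Sel_{3^\infty}(E_k/\Q)\cong H_3\times H_3$. Since $(\ddagger)$ holds for all $x$, the same curve has $\Sel_{2^\infty}(E_k/\Q)\cong H_2\times H_2$.

These Selmer groups are finite. So $E_k$ has rank zero and $\Sha(\Q,E_k)[6^\infty]\cong H\times H$. As $k$ is positive and is neither a square nor a cube, $E_k(\Q)$ has no torsion.

Finally, $k$ is sixth-power-free, its largest prime factor is $w$, and $k\leq Z^{3\lambda+2t+1}$. We have thus found $\gg Z^\lambda/\log Z$ distinct values of $k$ below this bound, for every large $Z$. Since $t$ does not depend on $\lambda$, taking $\lambda$ large gives the exponent $1/3-\epsilon$. \qed

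\section{Further questions}
\noindent
The heuristics of \cite{BKLPR} predict, for all elliptic curves ordered by height, that the primary components of $\Sha$ behave independently. The Main Theorem shows that there is no constraint between the components at $2$ and $3$, but it is only an existence theorem.

\begin{ques}
Does each group in the Main Theorem occur for a positive proportion of the integers $k$?
\end{ques}
\noindent
The primes $2$ and $3$ enter our argument as the possible prime orders of an automorphism of an elliptic curve. A twist of order $p$ leaves $T/\pi$ unchanged, and this is what produces the module $\TT$. We have no substitute for $p\geq5$, and the following parts of Clark's conjecture are untouched.

\begin{ques}
a) Does $(\mathrm{C}_n)$ hold for all powers $n$ of $5$?\\
b) Are there infinitely many primes $p$ such that $\Sha(\Q,E)[p]\neq0$ for some elliptic curve $E_{/\Q}$?
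\end{ques}

\begin{thebibliography}{99}
\bibitem{ABS} L. Alp\"oge, M. Bhargava and A. Shnidman, \emph{Integers expressible as the sum of two rational cubes}, arXiv:2210.10730.
\bibitem{BKLPR} M. Bhargava, D. Kane, H. Lenstra, B. Poonen and E. Rains, \emph{Modeling the distribution of ranks, Selmer groups, and Shafarevich-Tate groups of elliptic curves}, Camb. J. Math. 3 (2015), 275--321.
\bibitem{BKLS} M. Bhargava, Z. Klagsbrun, R. Lemke Oliver and A. Shnidman, \emph{Elements of given order in Tate-Shafarevich groups of abelian varieties in quadratic twist families}, Algebra Number Theory 15 (2021), 627--655.
\bibitem{BC} M. Biswas and B. Creutz, \emph{Arbitrary finite subgroups of Tate-Shafarevich groups over function fields}, arXiv:2612.19829.
\bibitem{Bolling} R. B\"olling, \emph{Die Ordnung der Schafarewitsch-Tate-Gruppe kann beliebig gro\ss{} werden}, Math. Nachr. 67 (1975), 157--179.
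\bibitem{CasselsIV} J. W. S. Cassels, \emph{Arithmetic on curves of genus 1, IV}, J. Reine Angew. Math. 211 (1962), 95--112.
\bibitem{CasselsVI} J. W. S. Cassels, \emph{Arithmetic on curves of genus 1, VI}, J. Reine Angew. Math. 214/215 (1964), 65--70.
\bibitem{CasselsVIII} J. W. S. Cassels, \emph{Arithmetic on curves of genus 1, VIII}, J. Reine Angew. Math. 217 (1965), 180--199.
\bibitem{Clark} P. L. Clark, \emph{Curves over global fields violating the Hasse Principle}, arXiv:0905.3459.
\bibitem{DD} T. Dokchitser and V. Dokchitser, \emph{On the Birch-Swinnerton-Dyer quotients modulo squares}, Ann. of Math. 172 (2010), 567--596.
\bibitem{Fisher} T. Fisher, \emph{Some examples of 5 and 7 descent for elliptic curves over $\Q$}, J. Eur. Math. Soc. 3 (2001), 169--201.
\bibitem{KS} P. Koymans and A. Smith, \emph{Sums of rational cubes and the $3$-Selmer group}, arXiv:2405.09311.
\bibitem{LOS} R. Lemke Oliver and A. Smith, \emph{Faithful Artin induction and the Chebotarev density theorem}, arXiv:2405.08383.
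\bibitem{Matsuno} K. Matsuno, \emph{Construction of elliptic curves with large Iwasawa $\lambda$-invariants and large Tate-Shafarevich groups}, Manuscripta Math. 122 (2007), 289--304.
\bibitem{MRK} B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004), no. 799.
\bibitem{MR} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010), 541--575.
\bibitem{Olson} J. E. Olson, \emph{A combinatorial problem on finite abelian groups, I}, J. Number Theory 1 (1969), 8--10.
\bibitem{Smith} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.
\bibitem{TT} T. Taniguchi and F. Thorne, \emph{Secondary terms in counting functions for cubic fields}, Duke Math. J. 162 (2013), 2451--2508.
\bibitem{Cyc} \emph{Tate-Shafarevich groups in cyclic cubic extensions of equal discriminant}, preprint, arXiv:2612.32072.
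\bibitem{Wilson} R. M. Wilson, \emph{A lemma on polynomials modulo $p^m$ and applications to coding theory}, Discrete Math. 306 (2006), 3154--3165.
\bibitem{WZ} H. Wu and L. Zhu, \emph{Rank-two twists of the Fermat cubic with $3$-primary Tate-Shafarevich group $(\Z/3\Z)^{2m}$}, arXiv:2611.29541.
\end{thebibliography}

\end{document}
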